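# Radiative relaxation of the Schwinger atom through harmonics of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schwinger atom, the state of the classical bosonized Schwinger model in which a soliton screens a fixed point charge. Its formation was observed numerically by Pham, Zager, Fan and Türeci, and here we treat it analytically on the infinite line. For every coupling $g$ the atom is the only static state, and it has exactly one internal mode. We prove that every small finite-energy excitation radiates away for all $g\ge0.49$, and for all smaller $g$ outside a sequence tending to zero. An oscillation of amplitude $\delta$ has a half-life of order $\delta^{-(2N-2)}$, where $N$ is the first harmonic of the mode that can propagate. Since $N$ grows like $1/g$, the proof requires the nonlinear Fermi golden rule at every order. We establish it by continuing the radiation amplitude through all intermediate thresholds to strong coupling, where its sign can be determined. For large $g$ we also prove that solutions with a symmetric charge distribution relax to the atom at any energy.

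## I. Introduction

Bosonization turns the electrodynamics of massive fermions in 1+1 dimensions into a Sine-Gordon (SG) model with an additional mass term [2]. Classical solutions of this model describe screening and pair creation, and for massless fermions they can be computed exactly [3]. Pham, Zager, Fan and Türeci [1] simulated the massive case in the presence of a fixed charge. They found that a soliton is captured, oscillates about the charge and slowly loses energy, and they named the resulting state the Schwinger atom. They inferred that the soliton eventually stops, while also describing the late-time dynamics as limit cycle behavior. A simulation of finite length cannot distinguish a limit cycle from sufficiently slow decay.

This paper has three aims: (1) to determine the static atom and its linear modes at every coupling, (2) to prove that small oscillations decay and to find their lifetime, and (3) to prove relaxation for a class of excitations of unrestricted energy.

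An internal mode decays when one of its harmonics couples to the continuum. The nonvanishing of this coupling is called the nonlinear Fermi golden rule [4,5]. For kinks that radiate at the second harmonic, the mechanism was analyzed in Ref. [6] and made rigorous in Refs. [7,8]. Recent work covers moving kinks [9] and global decay for quartic nonlinearities [10]. For higher harmonics, the one-dimensional stability theorems of Refs. [11,12] assume both the golden rule and a repulsivity condition. The golden rule is known to hold for generic nonlinearities in three dimensions [13], but this does not decide it for a given model. Slow decay through high harmonics was also predicted, without proof, for the SG equation on a wormhole [14]. We know of no published verification of the golden rule at all orders for a specific family of kinks.

Less is known about large excitations. The virial results for odd solutions [7,8,15] require small data, and the global attraction theorem of Ref. [16] concerns a nonlinearity concentrated at a point.

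Several of our tools are borrowed. The virial estimates are those of Kowalczyk, Martel and Muñoz [7,17]. The refined profile, its energy balance, and the combination of virial and smoothing estimates follow Cuccagna and Maeda [11,18]. The new ingredients are the spectral analysis at all couplings, the verification of the golden rule at all orders, and a frequency filter that removes the smallness assumption at strong coupling.

## II. Summary of Results

We first show that the atom is unique and has a single internal mode (Theorem 1). Let $\nu(g)$ be the frequency of this mode divided by the meson mass. It increases from 0 to 1 with $g$, and thereby divides the coupling axis into windows. In the $N$-th window, the $N$-th harmonic is the first one in the continuum.

We then prove that the amplitude of this harmonic never vanishes in the window $N=2$, and has only finitely many zeros in each other window (Theorem 2). These zeros and the window edges form a set $\mathcal E\subset(0,0.49)$ whose only accumulation point is $0$.

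Our main result is that the atom is asymptotically stable for every $g\notin\mathcal E$ (Theorem 3). The perturbation need only be small in energy, with no symmetry or localization. In particular, there is no limit cycle near the atom. We also determine the half-life up to constant factors.

Finally, for large $g$, we bound the local excitation of any finite-energy solution by the field at the position of the charge (Theorem 4). It follows that every symmetric solution relaxes, whatever its energy.

Section III introduces the model and the basic identities. Section IV treats the static atom, Section V its radiation amplitude, and Section VI the long-time dynamics. The second-harmonic estimate is given in Appendix A and the linear estimates in Appendix B.

## III. Background

### A. The Sine-Gordon equation with a point charge

In the normalization of Ref. [1], the field around a unit external charge obeys

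$$\partial_t^2\varphi-\partial_x^2\varphi+g^2\big(\varphi-2\pi\Theta(x)\big)+\sin\varphi=0,\tag{1}$$

where $\Theta$ is the step function and $g>0$. We measure $x$ and $t$ in units of the inverse meson mass $(1+g^2)^{-1/2}$ and set $\lambda=1/(1+g^2)$. Strong coupling then means $\lambda\to0$, and Eq. (1) becomes

$$\partial_t^2\varphi-\partial_x^2\varphi+W'(\varphi-2\pi\Theta)=0,\qquad W(s)=\tfrac12(1-\lambda)s^2+\lambda(1-\cos s).\tag{2}$$

The conserved energy is

$$E=\int\Big[\tfrac12\varphi_t^2+\tfrac12\varphi_x^2+W(\varphi-2\pi\Theta)\Big]dx.\tag{3}$$

Since $W'$ is globally Lipschitz, finite-energy solutions are unique and exist for all time. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and pairing of $L^2(\mathbb R)$, and $\|\cdot\|_T$ for the norm of $L^2((0,T)\times\mathbb R)$.

### B. Virial and local energy estimates

For $A>0$ let $\zeta=e^{-|x|/A}$, $\theta=\int_0^x\zeta^2$ and $\Lambda v=\theta v_x+\frac12\zeta^2v$. Suppose that

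$$\dot v_1=v_2+F_1,\qquad \dot v_2=\partial_x^2v_1-W'(v_1)+F_2.$$

Integration by parts, extended to $H^1\times L^2$ by density, gives

$$\frac{d}{dt}\langle\Lambda v_1,v_2\rangle=-\|(\zeta v_1)_x\|^2+\frac{v_1(0)^2}{A}+\lambda\!\int\!\zeta^2\big(1-\cos v_1-\tfrac12v_1\sin v_1\big)+\langle\Lambda F_1,v_2\rangle+\langle\Lambda v_1,F_2\rangle.\tag{4}$$

We also use

$$\|\zeta v^2\|\le2A\|v\|_\infty\|(\zeta v)_x\|,\qquad |\zeta(x)v(x)|\le|v(0)|+|x|^{1/2}\|(\zeta v)_x\|.\tag{5}$$

The first inequality is from Ref. [17]. It follows by writing $\zeta^2v^4=e^{2|x|/A}(\zeta v)^4$ and integrating by parts on each half-line, where the boundary term has a favorable sign.

For a weight $\rho=e^{-c|x|}$, set $\|v\|_\rho^2=\int\rho^2(v_1^2+v_{1x}^2+v_2^2)$. Differentiating $\int\rho^2v_1v_2$ and $\|v\|_\rho^2$ gives

$$\int_0^T\!\|v\|_\rho^2\lesssim\sup_t\|v\|_\rho^2+\|\rho v_1\|_T^2+\|\rho v_{1x}\|_T^2+\int_0^T\!\|F\|_\rho^2,\qquad \Big|\frac{d}{dt}\|v\|_\rho^2\Big|\lesssim\|v\|_\rho^2+\|F\|_\rho^2.\tag{6}$$

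By the second bound, $\|v(t)\|_\rho\to0$ whenever $\|v\|_\rho$ and $\|F\|_\rho$ are square integrable in time.

## IV. The Schwinger atom

### A. The static solution

A static solution of finite energy is $C^1$ and satisfies $\frac12\varphi_x^2=W(\varphi-2\pi\Theta)$ on each half-line. Continuity of $\varphi_x$ requires $W(\varphi(0))=W(\varphi(0)-2\pi)$. The cosines cancel, so $\varphi(0)=\pi$.

Since $W$ vanishes only at zero, there is exactly one such solution. It is $\varphi_0(x)=w(-x)$ for $x<0$ and $\varphi_0(x)=2\pi-w(x)$ for $x>0$, where

$$w'=-\sqrt{(1-\lambda)w^2+4\lambda\sin^2(w/2)},\qquad w(0)=\pi.\tag{7}$$

We say that a solution *relaxes* if $(\varphi-\varphi_0,\varphi_t)\to0$ in $H^1\times L^2$ on every bounded interval as $t\to\infty$.

Linearizing about $\varphi_0$ gives

$$L=-\partial_x^2+1-q(|x|),\qquad q=\lambda(1-\cos w).\tag{8}$$

The square root in Eq. (7) decreases with $\lambda$, so $w(x)$ increases with $\lambda$. Moreover, if $w=4\arctan e^{-y}$, then $1\le y'\le\pi/2$. Hence

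$$\pi e^{-x}\le w\le4\arctan e^{-x}\le 4e^{-x},\qquad 2\lambda\,\mathrm{sech}^2\frac{\pi x}{2}\le q\le2\lambda\,\mathrm{sech}^2x.\tag{9}$$

### B. The internal mode

**Theorem 1.** *For every $g>0$, $L$ has exactly one eigenvalue $\nu^2\in(0,1)$, and $Lf=f$ has no nonzero bounded solution. The function $\nu(g)$ is analytic, has positive derivative, and increases from 0 to 1. It satisfies*

$$1-\tfrac14\big(\sqrt{1+8\lambda}-1\big)^2\le\nu^2\le\tfrac\pi4(1-\lambda)\sqrt{4\lambda+\pi^2(1-\lambda)}.\tag{10}$$

*Proof.* On $x\geq0$ put $h=\cos(w/2)\ge0$. Equation (7) gives

$$-(h''+qh)=(1-\lambda)\Big(\frac{w^2}{4}\cos\frac w2+\frac w2\sin\frac w2\Big)=:r>0.$$

Let $f_0''+qf_0=0$ with $f_0\to1$ at $+\infty$. Then $(hf_0'-h'f_0)'=rf_0$. If $f_0$ had a largest zero $x_1\ge0$, integration would give

$$-h(x_1)f_0'(x_1)=\int_{x_1}^\infty rf_0>0.$$

This is impossible because $f_0'(x_1)>0$. Thus $f_0>0$ on $[0,\infty)$, and $f_0'(0)=\int_0^\infty qf_0>0$. So there is neither an odd nor an even bounded solution at threshold.

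By Sturm's theorem, imposing a Dirichlet condition at the origin leaves no spectrum below 1. This is a single linear constraint, so $L$ has at most one eigenvalue below 1. It has one because $q>0$. The exponential decay of $q$ excludes eigenvalues in the continuum.

Write $\nu^2=1-\kappa^2$. The ground state of the well $V_0\,\mathrm{sech}^2(cx)$ satisfies $\kappa(\kappa+c)=V_0$, so Eq. (9) implies

$$\kappa(\kappa+1)\le2\lambda\le\kappa(\kappa+\pi/2).\tag{11}$$

This proves the lower bound in Eq. (10). For the upper bound, use $\varphi_0'$ as a trial function. It satisfies $\langle\varphi_0',L\varphi_0'\rangle=2\pi(1-\lambda)\varphi_0'(0)$ and $\|\varphi_0'\|^2\ge8$.

The eigenvalue is simple, hence analytic in $\lambda$, and $\partial_\lambda q>0$ gives $d\nu^2/d\lambda<0$. The two limits follow from Eq. (10). ∎

The eigenfunction $Y$ is even and positive, and we normalize it by $Y\sim e^{-\kappa|x|}$. Define $g_n$ by $\nu(g_n)=1/n$, with $g_1=\infty$. The $N$-th window is $g_N<g<g_{N-1}$, in which

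$$(N-1)\nu<1<N\nu.$$

Equation (10) gives $0.4<g_2<0.49$ and shows that $N$ is of order $1/g$ at weak coupling. Table I evaluates the bounds at four couplings used in Ref. [1].

| $g$ | $\nu$ | $N$ |
|---|---|---|
| 0.1 | between 0.114 and 0.126 | 8 or 9 |
| 0.3 | between 0.330 and 0.371 | 3 or 4 |
| 0.4 | between 0.425 and 0.488 | 3 |
| 1.0 | above 0.786 | 2 |

*Table I. Frequency of the internal mode and its first radiating harmonic, from Eq. (10).*

## V. Radiation from the internal mode

### A. The radiation amplitude

Fix $g$ in the $N$-th window. Starting from $Y_1=Y$, define the harmonics recursively by

$$S_k=\lambda\,[z^k]\sin\Big(\varphi_0+\sum_{j<k}Y_jz^j\Big),\qquad (L-k^2\nu^2)Y_k=-S_k,\tag{12}$$

where $[z^k]$ extracts a Taylor coefficient. For $2\le k<N$, Theorem 1 gives a unique decaying $Y_k$. Both $Y_k$ and $S_k$ have parity $(-1)^{k+1}$.

Let $\psi$ solve $L\psi=N^2\nu^2\psi$ with the parity of $S_N$. Normalize it by $\psi'(0)=1$ for even $N$ and by $\psi(0)=1$ for odd $N$. The golden rule requires that

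$$\Gamma_N=\int_0^\infty S_N\psi\,dx\tag{13}$$

be nonzero.

**Theorem 2.** *$\Gamma_2>0$ for every $g>g_2$. For each $N\ge3$, $\Gamma_N$ has finitely many zeros in the $N$-th window.*

The first statement is proved in Appendix A. The second cannot be obtained by perturbation theory inside the window, which is a bounded interval. We therefore continue $\Gamma_N$ out of the window, all the way to $\lambda=0$.

### B. Continuation through the thresholds

Let $\lambda_n=1/(1+g_n^2)$. For $0\le\lambda\le\lambda_N$, with $\nu=1$ at $\lambda=0$, define

$$\kappa_k=\sqrt{1-k^2\nu^2}\quad(k\nu\le1),\qquad \kappa_k=-ip_k,\quad p_k=\sqrt{k^2\nu^2-1}\quad(k\nu\ge1).$$

This traces a continuous curve $\mathcal C$ in the variables $(\lambda,\kappa_1,\dots,\kappa_N)$. We treat these variables as independent and complex near $\mathcal C$, and work on $x\ge0$.

Let $\mathcal F$ be the Banach algebra of continuous functions $h=h_\infty+O(e^{-x/2})$. Equation (7) has the form $(\log w)'=-1+O(w^2)$, with a right-hand side analytic in $(\lambda,w)$. Therefore $q$, $\sin\varphi_0$ and $\cos\varphi_0$ belong to $\mathcal F$ and are holomorphic in $\lambda$ near $[0,1]$.

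Suppose that $h\in\mathcal F$ and

$$\operatorname{Re}\mu+\tfrac12>|\operatorname{Re}\kappa|,\qquad\mu^2\ne\kappa^2.\tag{14}$$

Then the equation $P''-\kappa^2P+qP=e^{-\mu x}h$ has a solution in $e^{-\mu x}\mathcal F$ that depends holomorphically on all the data. To construct it, subtract $h_\infty e^{-\mu x}/(\mu^2-\kappa^2)$. The remainder solves

$$\tilde P(x)=\int_x^\infty\frac{\sinh\kappa(y-x)}{\kappa}\big[\tilde h(y)-q(y)\tilde P(y)\big]dy,\qquad \tilde h=O\big(e^{-(\operatorname{Re}\mu+1/2)y}\big).$$

The Neumann series of this Volterra equation converges locally uniformly in the parameters, and also determines $P'(0)$. The same construction gives the homogeneous solution $f_\kappa\sim e^{-\kappa x}$ in $e^{-\kappa x}\mathcal F$, for $\operatorname{Re}\kappa>-1/4$.

Set $Y_1=f_{\kappa_1}$. Inductively, $S_k$ is a finite sum of terms in $e^{-\mu x}\mathcal F$, with

$$\mu=\kappa_{k_1}+\dots+\kappa_{k_j},\qquad k_1+\dots+k_j=k,\qquad j\ge2.$$

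We check Eq. (14) with $\kappa=\kappa_k$ at every point of $\mathcal C$. Each $k_i$ is smaller than $k$, so $\operatorname{Re}\mu\ge\operatorname{Re}\kappa_k\ge0$. If some $\kappa_{k_i}$ is positive, then $\operatorname{Re}\mu>\operatorname{Re}\kappa_k$. Otherwise $\mu=-i\sum_ip_{k_i}$. Since $p_n/n=\sqrt{\nu^2-n^{-2}}$ is strictly increasing in $n$,

$$0\le\sum_ip_{k_i}<p_k.$$

In both cases $\mu^2\ne\kappa_k^2$. Physically, several harmonics can never combine into a higher one while conserving both frequency and momentum.

Summing the solutions for the individual terms gives $P_k$ with $P_k''-\kappa_k^2P_k+qP_k=S_k$. Let $B_kf$ denote $f(0)$ for even $k$ and $-f'(0)$ for odd $k$, and set

$$Y_k=P_k-\frac{B_kP_k}{B_kf_{\kappa_k}}\,f_{\kappa_k},\qquad 2\le k<N.\tag{15}$$

The denominator does not vanish on $\mathcal C$. For $\kappa_k\ge0$, a zero would give a second eigenvalue or a bounded threshold solution, contrary to Theorem 1. For $\kappa_k=-ip_k\neq0$, a zero would contradict the nonzero Wronskian of $f_{\kappa_k}$ and its complex conjugate. This closes the induction, and shows that $B_NP_N$ is holomorphic near $\mathcal C$.

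Inside the $N$-th window, Eq. (15) gives the decaying solutions of Eq. (12), and $P_N$ decays as well. Green's identity then yields

$$\Gamma_N=P_N(0)\psi'(0)-P_N'(0)\psi(0)=B_NP_N.$$

Between thresholds, $B_NP_N$ is real-analytic in $\lambda$ along $\mathcal C$. Near a threshold $\lambda_k$ with $k\geq2$, the parameter $\lambda$ is a holomorphic function of $\kappa_k^2$, because $d\nu/d\lambda\ne0$. Thus $B_NP_N$ is holomorphic in the single variable $\kappa_k$, and the two sides of the threshold are two rays from $\kappa_k=0$.

Infinitely many zeros in the $N$-th window would accumulate in its closure. By the identity theorem, $B_NP_N$ would then vanish for all $0<\lambda\le\lambda_N$.

### C. The strong-coupling limit

Every $S_k$ carries a factor $\lambda$. As $\lambda\to0$ we therefore have $Y_k=O(\lambda)$ for $k\ge2$ and $Y_1\to1$, term by term in $\mathcal F$. Also $w\to\pi e^{-x}$ and $p_N\to p=\sqrt{N^2-1}$.

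Consequently $P_N/\lambda$ tends to the solution in $\mathcal F$ of $P''+p^2P=\sin^{(N)}(\varphi_0)/N!$. The limit of $B_NP_N/\lambda$ is thus a nonzero multiple of

$$I_s=\int_0^\infty\!\sin(\pi e^{-x})\sin px\,dx\quad(N\text{ even}),\qquad I_c=\int_0^\infty\!\big[\cos(\pi e^{-x})-1\big]\cos px\,dx\quad(N\text{ odd}).$$

Under $x\to x+i\pi$, the function $\sin(\pi e^{-x})$ changes sign and $\cos(\pi e^{-x})-1$ is unchanged. Multiply each by $e^{ipx}$ and apply Cauchy's theorem to the half-strip $\operatorname{Re}x>0$, $0<\operatorname{Im}x<\pi$. This gives

$$\begin{aligned}(1+e^{-\pi p})I_s&=\int_0^\pi\sin(\pi\cos\vartheta)\cosh(\pi\sin\vartheta)\,e^{-p\vartheta}d\vartheta,\\-(1-e^{-\pi p})I_c&=\int_0^\pi\sin(\pi\cos\vartheta)\sinh(\pi\sin\vartheta)\,e^{-p\vartheta}d\vartheta.\end{aligned}\tag{16}$$

In both integrals, the factor multiplying $e^{-p\vartheta}$ is positive on $(0,\pi/2)$ and odd about $\pi/2$. Since $e^{-p\vartheta}$ is decreasing, both integrals are positive for every $p>0$. Hence $B_NP_N$ does not vanish identically, which proves the second statement of Theorem 2. ∎

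We let $\mathcal E$ consist of the thresholds $g_n$, $n\geq2$, and the zeros of each $\Gamma_N$ in its window. It lies in $(0,g_2]$ and accumulates only at zero.

## VI. Long-time dynamics

### A. Small excitations

Write $u=\varphi-\varphi_0$ and $U=(u,u_t)$. The amplitude $a(t)$ of the internal mode is defined by

$$\|Y\|^2a^2=\langle Y,u\rangle^2+\nu^{-2}\langle Y,u_t\rangle^2.$$

**Theorem 3.** *Let $g\notin\mathcal E$ lie in the $N$-th window. There are $\delta_0,C>0$ such that every solution with $\delta=\|U(0)\|_{H^1\times L^2}\le\delta_0$ stays within $C\delta$ of the atom, relaxes, and satisfies $\int_0^\infty a^{2N}dt\le C\delta^2$.*

*If moreover $a(0)\ge c_0\delta$ for a fixed $c_0>0$, and $\delta>0$ is small enough, then the first time $T_{1/2}$ at which $a=a(0)/2$ obeys*

$$C_1^{-1}\delta^{-(2N-2)}\le T_{1/2}\le C_1\delta^{-(2N-2)},\tag{17}$$

*where $C_1$ depends only on $g$ and $c_0$.*

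The proof has five steps. We take $A$ large and $\delta\le A^{-2}$. Implicit constants depend on $g$, but not on $A$, $\delta$ or $T$.

#### 1. The oscillating profile

The perturbation solves $u_{tt}+Lu+\mathcal N(u)=0$, where

$$\mathcal N(u)=\lambda\big[\sin(\varphi_0+u)-\sin\varphi_0-u\cos\varphi_0\big].$$

Equivalently, $\dot U=J\nabla H(U)$, with $J(v_1,v_2)=(v_2,-v_1)$ and $H=E-E[\varphi_0]$. Since $L\ge\nu^2$, we have $H\asymp\|U\|_{H^1\times L^2}^2$ near zero. Energy conservation therefore keeps $U$ of size $\delta$ for all time.

Fix $0<\alpha<\kappa_{N-1}$. Let $\mathcal S$ be the space of functions $\phi$ with $\cosh(\alpha x)\phi\in H^2$, and set $\rho=e^{-\alpha|x|/4}$. For $z\in\mathbb C$ we seek

$$\phi(z)=\sum_{1\le j+k\le N}\phi_{jk}z^j\bar z^k,\qquad X(z)=-i\varpi(|z|^2)z.$$

Here the $\phi_{jk}=\phi_{kj}\in\mathcal S$ are real, $\phi_{10}=Y$, and $\varpi$ is a real polynomial with $\varpi(0)=\nu$. Let $\mathcal D$ denote differentiation along $X$, and put $R=\mathcal D^2\phi+L\phi+\mathcal N(\phi)$.

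The coefficient of $z^j\bar z^k$ in $R$ is $(L-(j-k)^2\nu^2)\phi_{jk}$ plus terms of lower degree. We treat these coefficients in order of degree.

- If $|j-k|<N$ and $|j-k|\ne1$, the operator is invertible on $\mathcal S$ by Theorem 1, and we cancel the coefficient.
- If $|j-k|=1$, we choose the next coefficient of $\varpi$ to remove the component along $Y$, and invert on $Y^\perp$.
- For $(j,k)=(N,0)$, we choose $\phi_{N0}$ proportional to $Y$ so as to remove the component along $Y$.

The terms without $\bar z$ reproduce Eq. (12). With $P_c$ the projection onto $Y^\perp$, we obtain in $\mathcal S$

$$R=G(z^N+\bar z^N)+O(|z|^{N+1}),\qquad G=P_cS_N.\tag{18}$$

The remainder is smooth in $z$ and keeps its order under $\mathcal D$. The profile $\Phi=(\phi,\mathcal D\phi)$ satisfies

$$V:=\mathcal D\Phi=J\nabla H(\Phi)+\mathbf R,\qquad\mathbf R=(0,R).$$

#### 2. Modulation

Let $\Omega(v,v')=\langle v_1,v_2'\rangle-\langle v_2,v_1'\rangle$, and let $\Phi'$ be the real differential of $\Phi$. The form $\Omega$ is nondegenerate on the range of $\Phi'(0)$. The implicit function theorem therefore gives

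$$U=\Phi(z)+\eta,\qquad\Omega(\Phi'(z)\xi,\eta)=0\quad\text{for all }\xi\in\mathbb C,$$

with $z\in C^1$ and $|z|+\|\eta\|_{H^1\times L^2}\lesssim\delta$. Orthogonality implies $|\langle Y,\eta_i\rangle|\lesssim|z|\,\|\eta\|_\rho$, and hence $a=2\|Y\||z|(1+O(\delta))$.

With $d=\dot z-X(z)$, the equation of motion becomes

$$\dot\eta+\Phi'd=J\big[\nabla H(\Phi+\eta)-\nabla H(\Phi)\big]-\mathbf R.\tag{19}$$

Differentiate the orthogonality condition and insert Eq. (19). The coefficient of $d$ is an invertible matrix. The terms linear in $\eta$ at $z=0$ involve only $\langle Y,\eta_i\rangle$, and the leading term of $R$ drops out because $G\perp Y$. Thus

$$|d|\lesssim\delta\big(|z|^N+\|\eta\|_\rho\big).\tag{20}$$

#### 3. The virial estimate

Define

$$Z=\|z^N\|_{L^2(0,T)},\quad M=\|\rho\eta_1\|_T,\quad D=\|(\zeta\eta_1)_x\|_T,\quad K^2=\int_0^T\|\eta\|_\rho^2\,dt.$$

Equation (19) has the form considered in Section III B, with $F_1=-\phi'd$ and

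$$F_2=-\lambda\big[\sin(\varphi_0+\phi+\eta_1)-\sin(\varphi_0+\phi)-\sin\eta_1\big]-R-(\mathcal D\phi)'d.$$

Both terms are localized:

$$|F_1|+|\partial_xF_1|\lesssim e^{-\alpha|x|}|d|,\qquad|F_2|\lesssim e^{-\alpha|x|}\big(|\eta_1|+|z|^N+|d|\big).$$

For large $A$ we have $\|\rho\eta_{1x}\|_T\lesssim D+M$ and $\int_0^T\eta_1(0)^2\lesssim M(M+D)$. Also $|\theta|\le\min(|x|,A)$. Equations (4), (5) and (20) now give

$$D^2\lesssim A\delta^2+(M+Z+\delta K)(M+D)+\delta(Z+K)K+A^2\delta^2D^2.$$

Equation (6) gives $K\lesssim\delta+D+M+Z$. Since $A\delta$ is small,

$$D+K\lesssim A^{1/2}\delta+M+Z.\tag{21}$$

#### 4. The outgoing field

Let $\chi(x)=\chi_0(x/A)$ be a smooth cutoff, equal to 1 on $[-A,A]$ and supported in $[-2A,2A]$. Then $v=\chi\eta$ solves

$$\dot v_1=v_2+\chi F_1,\qquad\dot v_2=-Lv_1-G(z^N+\bar z^N)+F_3,$$

where

$$F_3=-2\chi'\eta_{1x}-\chi''\eta_1-\chi\big[\mathcal N(\phi+\eta_1)-\mathcal N(\phi)+(\mathcal D\phi)'d\big]-\big[\chi R-G(z^N+\bar z^N)\big].$$

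By Eq. (5), the $L^2$ norms of $\eta_{1x}$ and $\eta_1/A$ on $(0,T)\times[-2A,2A]$ are $O(D+K)$. We estimate $F_3$ in the norm $\|F\|_*=\int\|F(\cdot,x)\|_{L^2(0,T)}dx$, using the Cauchy–Schwarz inequality in $x$.

- The two commutator terms are $O(A^{-1/2}(D+K))$.
- The nonlinear term is bounded pointwise by $C\delta|\eta_1|$, and so is $O(\delta A^{3/2}(D+K))$.
- The remaining terms, and $\chi F_1$, are $O((\delta+e^{-\alpha A})(Z+K))$ by Eqs. (18) and (20).

Altogether $\|\chi F_1\|_*+\|F_3\|_*\lesssim A^{-1/2}(D+K+Z)$. The same bound holds for $\|\rho(\eta_1-P_cv_1)\|_T$, by Eq. (5) and the estimate on $\langle Y,\eta_1\rangle$.

Introduce the field emitted by the mode,

$$\eta^{\rm out}=-\int_0^t\frac{\sin((t-t')\sqrt L)}{\sqrt L}\,G\,(z^N+\bar z^N)(t')\,dt'.$$

The smoothing estimate (B2) gives

$$\|\rho\eta^{\rm out}\|_T\lesssim Z,\qquad\|\rho(\eta_1-\eta^{\rm out})\|_T\lesssim\delta+A^{-1/2}(D+K+Z).$$

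These bound $M$. Inserting that bound into Eq. (21) and taking $A$ large, we find

$$D+K\lesssim A^{1/2}\delta+Z,\qquad\|\rho(\eta_1-\eta^{\rm out})\|_T\lesssim\delta+A^{-1/2}Z.\tag{22}$$

Now set $s=z^N$. It satisfies $\dot s=-iN\nu s+r$, with $\|r\|_{L^2(0,T)}\lesssim\delta^2(Z+K)$. Equations (B3) and (22) yield

$$\big\|\langle G,\eta_1\rangle+c_Ns+\bar c_N\bar s\big\|_{L^2(0,T)}\lesssim\delta+A^{-1/2}Z,\tag{23}$$

where $c_N=\langle G,(L-N^2\nu^2-i0)^{-1}G\rangle$. By the eigenfunction expansion of $L$ and parity, $\operatorname{Im}c_N$ is a positive multiple of $\langle G,\psi\rangle^2=4\Gamma_N^2$. It is therefore positive for $g\notin\mathcal E$.

#### 5. Energy balance

We have $\frac{d}{dt}H(\Phi)=\Omega(V-\mathbf R,V+\Phi'd)$. Eliminate $\Omega(V,\Phi'd)$ with Eq. (19), and use

$$\Omega(V,\eta)=0,\qquad\mathcal DV=J\nabla^2H(\Phi)V+\mathcal D\mathbf R.$$

The terms $\Omega(V,\mathbf R)$ cancel, as do those containing $\nabla^2H$. This leaves

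$$\frac{d}{dt}H(\Phi)=-\langle\mathcal DR,\eta_1\rangle+\Omega(V'd,\eta)-\Omega(\mathbf R,\Phi'd)-\big\langle V_1,\mathcal N(\phi+\eta_1)-\mathcal N(\phi)-\mathcal N'(\phi)\eta_1\big\rangle.$$

Equations (18) and (20) then give

$$\frac{d}{dt}H(\Phi)=iN\nu(s-\bar s)\langle G,\eta_1\rangle+O\big(\delta(|s|^2+\|\eta\|_\rho^2)\big).\tag{24}$$

By Eq. (23), the leading part of the first term is $-2N\nu\operatorname{Im}c_N\,|s|^2$, plus multiples of $s^2$ and $\bar s^2$. These oscillate, and integrating the equation for $s^2$ gives $|\int_0^Ts^2|\lesssim\delta^{2N}+Z\|r\|_{L^2}$. Since $H(\Phi)=O(\delta^2)$, integration of Eq. (24) yields

$$\operatorname{Im}c_N\,Z^2\lesssim\delta^2+\delta Z+A^{-1/2}Z^2.$$

We now fix $A$ large enough to absorb the last term. Then $Z+K\lesssim\delta$, uniformly in $T$. The function $z$ is Lipschitz with $z^N\in L^2$, so $z\to0$. Equation (6) gives $\|\eta\|_\rho\to0$. This proves relaxation and the bound on $\int a^{2N}$.

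That bound gives $T_{1/2}(a(0)/2)^{2N}\lesssim\delta^2$, which is the upper estimate in Eq. (17). For the lower estimate, note that $H(\Phi)=\frac12\nu^2a^2(1+O(\delta))$ must change by an amount of order $\delta^2$ before time $T_{1/2}$. By Eq. (24) and the Cauchy–Schwarz inequality, its change up to time $T$ is $O(\delta^{N+1}T^{1/2}+\delta^3)$. Hence $T_{1/2}\gtrsim\delta^{2-2N}$. ∎

### B. Excitations of arbitrary energy

Call a solution *symmetric* if $\varphi(-x,t)=2\pi-\varphi(x,t)$, so that its charge density is even about the source. Equation (2) preserves this property. The class contains the SG kink at rest on the charge, together with any number of symmetrically placed soliton–antisoliton pairs.

**Theorem 4.** *There are absolute constants $g_*$ and $C$ such that, for $g\ge g_*$, every finite-energy solution satisfies*

$$\int_0^T\|U\|_\rho^2\,dt\le C\int_0^T|\varphi(0,t)-\pi|^2dt+C_E\qquad\text{for all }T>0.\tag{25}$$

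*Here $\rho=e^{-|x|/2}$, and $C_E$ depends only on the energy. In particular, every symmetric finite-energy solution relaxes.*

*Proof.* Take $A=4$ and $\lambda\le1/64$. Throughout, $C$ denotes absolute constants. The perturbation satisfies

$$u_{tt}=u_{xx}-W'(u)-\lambda b,\qquad b=\sin(\varphi_0+u)-\sin\varphi_0-\sin u,\qquad|b|\le8e^{-|x|}|u|.$$

Put $\tilde u=\zeta u$ and $\ell(s)=\min(s^2,|s|)$, and define

$$D=\|\tilde u_x\|_T,\qquad B=\|u(0,\cdot)\|_{L^2(0,T)},\qquad Q=\|\zeta\ell(u)\|_T.$$

Since $|1-\cos s-\frac12s\sin s|\le C\ell(s)^2$, Eqs. (4) and (5) give

$$D^2\le C_E+CB^2+C\lambda(D^2+Q^2).\tag{26}$$

Estimating $Q$ directly by Eq. (5) would cost a factor $\|u\|_\infty$, which grows with the energy. To avoid this, we split $u$ according to its frequency in time.

Let $\beta(\omega)$ be smooth and even, equal to 1 near $\omega^2=15/16$, and supported in $\omega^2\le31/32$. Set $v=\beta(i\partial_t)u$. The frequencies of $v$ cannot propagate, and we claim that $v$ is bounded independently of the energy. Indeed,

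$$\big|(\partial_t^2-\partial_x^2+1-\lambda)u\big|=\lambda|\sin\varphi-\sin\varphi_0|\le2\lambda.$$

On the support of $\beta$ we have $1-\lambda-\omega^2\ge1/64$. The multiplier $\beta(\omega)/(k^2+1-\lambda-\omega^2)$ therefore has a kernel bounded by $C(1+t^2)^{-1}e^{-|x|/16}$. Hence $|v|\le C$, and Eq. (5) gives

$$\|\zeta v^2\|\le C\|\beta(i\partial_t)\tilde u_x\|.$$

For the remainder, conjugating the equation by $\zeta$ gives

$$\tilde u_{tt}+\tfrac{15}{16}\tilde u=\tilde u_{xx}+\tfrac12\operatorname{sgn}(x)\tilde u_x+\tfrac12u(0,t)\,\delta_{x=0}+\lambda\zeta(u-\sin u-b)=:\mathcal R.\tag{27}$$

The right-hand side obeys

$$\|\mathcal R\|_{H^{-1}}\le C\big(\|\tilde u_x\|+|u(0,t)|+\lambda\|\zeta\ell(u)\|\big).$$

The function $\zeta(u-v)$ is obtained from $\mathcal R$ by the smooth multiplier $(1-\beta(\omega))/(\frac{15}{16}-\omega^2)$.

Both this multiplier and $\beta$ have bounded, rapidly decreasing kernels in $t$. The functions $\tilde u_x$ and $\mathcal R$ are bounded by $C_E$, in $L^2$ and $H^{-1}$ respectively, for all $t\in\mathbb R$. Times outside $(0,T)$ thus contribute at most $C_E$ to the $L^2(0,T)$ norm of either convolution. Using $\|f\|\le C(\|f\|_{H^{-1}}+\|f_x\|)$, we obtain

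$$\|\zeta v^2\|_T+\|\zeta(u-v)\|_T\le C(D+B+\lambda Q)+C_E.$$

The function $\ell$ has Lipschitz constant 2, so $\ell(u)\le2|u-v|+v^2$. For small $\lambda$ it follows that $Q\le C(D+B)+C_E$. Equation (26) then gives $D^2\le CB^2+C_E$, and Eqs. (5) and (6) imply Eq. (25).

A symmetric solution has $B=0$, so it relaxes by the second bound in Eq. (6). ∎

## VII. Discussion

We have proved that the Schwinger atom attracts all nearby finite-energy states at every coupling outside a discrete set.

Firstly, the results explain why the relaxation can resemble a limit cycle. The half-life is of order $\delta^{-2}$ for $g\geq0.49$. At weak coupling the exponent grows like $1/g$, and for a nonexceptional coupling near $0.1$ it is 14 or 16. The small-amplitude frequency, whose dependence on $g$ was noted in Ref. [1], is $\sqrt{1+g^2}\,\nu(g)$ in the units of Eq. (1).

Secondly, the golden rule at high order has been reduced to a sign in a solvable limit. The continuation uses the absence of further modes and threshold resonances, and the fact that $p_n/n$ increases. It may therefore apply to other pinned solitons.

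Thirdly, several questions remain open. We have not located the exceptional couplings below $g_2$, so the theorem does not certify a particular value such as $g=0.3$. The constants $\delta_0$ and $g_*$ are not explicit. Large asymmetric excitations, including a soliton launched from far away, are controlled only through Eq. (25). We also do not decide whether an exact Schwinger positronium exists. Without the external charge, the radiation of a small breather is exponentially small in its amplitude [19], and no finite harmonic expansion of the kind used here detects it.

## Appendix A: The second harmonic

For $N=2$ we have

$$\Gamma_2=\frac\lambda2\int_0^\infty Y^2\sin w\;\psi\,dx,\qquad\psi''+k^2\psi=0,\qquad k^2=p^2+q,$$

with $p^2=3-4\kappa^2>0$, $\psi(0)=0$ and $\psi'(0)=1$. By Eq. (11),

$$k^2\le3-3\kappa^2+\frac\pi2\kappa\le3+\frac{\pi^2}{48}<k_0^2,\qquad k_0=1.8.$$

Sturm comparison shows that the zeros of $\psi$ are at least $\pi/k_0$ apart, and that $\psi\ge\sin(k_0x)/k_0$ on $[0,\pi/k_0]$. Since $q$ decreases, $\psi'^2+k^2\psi^2\le1$.

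The function $Y$ decreases on $x>0$. This is because $Y''=(\kappa^2-q)Y$ changes sign once, from negative to positive, while $Y'$ vanishes at $0$ and at infinity. Let $x_0$ be the first positive zero of $\psi$, and let $\psi_-$ be the negative part of $\psi$. By Eq. (9), it suffices to prove

$$I_+:=\int_0^{x_0}\sin w\;\psi\,dx>I_-:=\int_{x_0}^\infty4e^{-x}\psi_-\,dx.$$

On an interval $[x_1,x_2]$, Eq. (9) and the concavity of the sine give

$$\sin w\ge\min\big\{2\tanh x_1\,\mathrm{sech}\,x_1,\ \sin(\pi e^{-x_2})\big\}.$$

Thus $\sin w\ge0.5$ on $[0.27,\pi/k_0]$, and $\sin w\ge0.8$ on $[0.49,1.2]$. Therefore

$$I_+\ge\frac{0.5\,(1+\cos0.486)+0.3\,(\cos0.882-\cos2.16)}{3.24}>0.40.$$

Suppose first that $p\le1$. Then $k^2\le1+2\,\mathrm{sech}^2x$, and the comparison solution $\sin x+\tanh x\cos x$ is positive on $(0,3\pi/4]$. Hence $x_0>3\pi/4$. Using $\psi_-\le x-x_0$, we get $I_-\le4e^{-3\pi/4}<0.38$.

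Suppose instead that $p>1$. The first negative arch has length at most $\pi$, and on it $\psi_-\le\sin(x-x_0)$. Later negative arches lie beyond $3\pi/k_0$, and on them $\psi_-\le1$. Hence

$$I_-\le2e^{-\pi/k_0}(1+e^{-\pi})+4e^{-3\pi/k_0}<0.39.$$

In both cases $\Gamma_2>0$. ∎

## Appendix B: Estimates for the linearized flow

We use the following facts from Ref. [20], valid when $\int(1+|x|)|q|<\infty$. The Jost solutions $e^{\pm ikx}n_\pm(x,k)$ satisfy $|n_\pm|\le C(1+\max(\mp x,0))$, uniformly in $\operatorname{Im}k\ge0$. Their Wronskian is continuous there, has modulus $2|k|+O(1)$, and is nonzero for real $k\ne0$.

By Theorem 1, the Wronskian vanishes only at $k=i\kappa$. Setting $k^2=\tau^2-1$, we find that the kernel of $(L-\tau^2)^{-1}P_c$ obeys

$$|\mathcal G_\tau(x,y)|\le C\,\frac{1+|x|}{1+|\tau|},\qquad\operatorname{Im}\tau\ge0.\tag{B1}$$

Near $\tau=\pm\nu$ the projection removes the pole, and the bound follows from the maximum principle.

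If $\dot v_1=v_2+F_1$ and $\dot v_2=-Lv_1+F_2$, then

$$\|\rho P_cv_1\|_T\lesssim\|v(0)\|_{H^1\times L^2}+\|F_1\|_*+\|F_2\|_*.\tag{B2}$$

For zero initial data, extend $F$ by zero past $T$ and take the transform $\hat v(\tau)=\int_0^\infty e^{i\tau t}v\,dt$. This gives $P_c\hat v_1=\mathcal G_\tau(\hat F_2-i\tau\hat F_1)$. The estimate follows from Eq. (B1) and the Plancherel and Minkowski inequalities.

For $F=0$, Eq. (B1) shows that the weighted spectral density of $\sqrt L$, namely $\frac{2\tau}{\pi}\rho\,(\operatorname{Im}\mathcal G_\tau)\,\rho$, is uniformly bounded on $L^2$. Kato's smoothness criterion [21] then gives $\int\|\rho e^{it\sqrt L}P_cf\|^2dt\lesssim\|f\|^2$, as required.

Finally, suppose that $\dot s=-iN\nu s+r$, and let

$$y(t)=\int_0^t\Big\langle G,\frac{\sin((t-t')\sqrt L)}{\sqrt L}G\Big\rangle s(t')\,dt'.$$

Then

$$\|y-c_Ns\|_{L^2(0,T)}\lesssim|s(0)|+\|r\|_{L^2(0,T)}.\tag{B3}$$

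To prove this, extend $r$ by zero past $T$ and put $c(\tau)=\langle G,\mathcal G_\tau G\rangle$. For $\operatorname{Im}\tau>0$,

$$\hat y-c_N\hat s=i\,\frac{c(\tau)-c_N}{\tau-N\nu}\,\big(s(0)+\hat r\big).$$

The function $c$ is bounded by Eq. (B1). It is analytic across $\tau=N\nu>1$, because $G$ and $q$ decay exponentially. The quotient is therefore $O((1+|\tau|)^{-1})$, and Plancherel's theorem with $\operatorname{Im}\tau\downarrow0$ gives Eq. (B3). The response to $\bar s$ is $\bar y$, since the kernel is real.
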